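\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\pr}[1]{[\![\,#1\,]\!]}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title{A critical Knudsen number for\\ hypersonic planar Couette flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A gas of hard spheres, described by the stationary Boltzmann equation, is sheared between two diffusely reflecting plates moving with velocities $\pm U$. We fix the Knudsen number, let $U\to\infty$, and prove that the flow has a sharp phase transition. Below a critical Knudsen number, every solution with the symmetry of the problem has shear stress and pressure of order $U^2$. Above it there are solutions for which both are of order $U$. In these the gas breaks into two cold blocks moving with the plates, and the pressure is carried by a vanishing fraction of the molecules. The threshold is the critical point of an explicit branching process. The proof rests on a priori estimates uniform in $U$ and on a descent in the velocity scale.
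\end{abstract}

\section{Introduction}

The Reynolds number of a gas flow is of the order of its Mach number divided by its Knudsen number. Planar Couette flow can therefore reach infinite Reynolds number in two ways. If the Knudsen number $\e$ tends to zero, one meets the ghost effect by curvature of Sone and Doi \cite{SD,So}, where a quantity that vanishes in the limit has a finite effect on the flow. Arkeryd, Esposito, Marra and Nouri \cite{AEMN} constructed the laminar solution of the Boltzmann equation in that regime, for a Mach number of order $\e^{2/3}$. This paper is about the other way: $\e$ is fixed and the speed $U$ of the plates tends to infinity.

The two classical descriptions of the flow disagree in this limit. The Navier--Stokes equations for hard spheres give a temperature of order $U^2$, hence a viscosity of order $\e U$ and a shear stress of order $\e U^2$. A collisionless gas has a shear stress of order $U$. For the Boltzmann equation, Abramov and Butkovskii \cite{AB} found numerically that at high Mach number the friction and the pressure are not monotone in $\e$. We ask which exponent is the true one at a given $\e$.

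The rigorous descriptions of Couette flow that we know of are perturbative. Besides \cite{AEMN}, they concern small Knudsen numbers \cite{ELM,DLSY} or small shear \cite{DLY,CZ}. Without smallness assumptions there are existence theorems in a slab, for measure solutions with a truncated kernel \cite{ACI} and for $L^1$-solutions with a given weighted mass \cite{AN}. They do not describe the solutions.

We show that both exponents occur, and that the change takes place at one precise value of $\e$. The problem is
\begin{equation}\label{BE}
v_y\frac{\partial F}{\partial y}=\frac1\e Q(F,F),\quad -1<y<1,\qquad \frac12\int_{-1}^1\!\int_{\R^3}F\,dv\,dy=1,
\end{equation}
where $Q(F,F)=Q^+(F,F)-\nu[F]F$ is the hard sphere collision operator:
\[
Q^+(f,h)(v)=\frac1{4\pi}\int_{\R^3}\!\int_{S^2}|v-v_*|f(v')h(v_*')\,d\omega\,dv_*,\qquad
\nu[f](v)=\int_{\R^3}|v-v_*|f(v_*)\,dv_*,
\]
with $2v'=v+v_*+|v-v_*|\omega$ and $v_*'=v+v_*-v'$. The plates have temperature $1$ and velocities $\pm Ue$, where $e=(1,0,0)$. They reflect diffusely:
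\begin{equation}\label{BC}
F(\pm1,v)=\frac1{2\pi}\exp\Big(-\frac{|v\mp Ue|^2}2\Big)\int_{\pm w_y>0}|w_y|F(\pm1,w)\,dw,\qquad \pm v_y<0.
\end{equation}
By a \emph{solution} we mean a non-negative distributional solution which is continuous in $y$ with values in $L^1((1+|v|)^kdv)$ for every $k$, and which has the symmetry of the problem,
\begin{equation}\label{sym}
F(-y,-v)=F(y,v).
\end{equation}
The shear stress and the pressure,
\[
\Sigma=-\int v_xv_yF\,dv,\qquad \Pi=\int v_y^2F\,dv,
\]
are independent of $y$.

The threshold comes from a chain reaction. Take two layers of molecules of unit density, one in $-\ell\le s<0$ with velocity $-e$, the other in $0\le s\le\ell$ with velocity $e$. Let a molecule of the first layer hit one of the second at $s=0$. Each of the two then flies until it leaves $[-\ell,\ell]$ or hits a molecule of a layer. In the latter case both partners fly on, and so forth. The layers are not depleted. Let $\ell_c$ be the supremum of the $\ell$ for which the expected total number of collisions is finite, and set
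\[
\e_c=1/\ell_c .
\]

Section 2 contains estimates for arbitrary solutions, uniform in $U$. Section 3 proves existence under a general constraint, and Section 4 studies the chain reaction. In Section 5 we show that a gas with pressure $o(U^2)$ must arrange itself into the two layers above, and that this is impossible when $\e<\e_c$. In Section 6 we show that for $\e>\e_c$ a pressure below a small multiple of $U^2$ is in fact of order $U$. This gap allows solutions to be continued from the collisionless regime down to any $\e>\e_c$.

Several ideas are borrowed. The splitting into cold and hot molecules goes back to Grad's picture of an infinitely strong shock \cite{Gr}. Collision cascades are classical in sputtering theory \cite{Si}. The words \emph{ignited} and \emph{quenched} were used by Tsao and Koch \cite{TK} for sheared suspensions. We use the mass coordinate as in \cite{ACI}, the entropy production as in \cite{AN}, singular weights and plane integrals in the spirit of \cite{Ma}, the iterated gain term as in \cite{Ab}, and the Povzner inequality in the form of \cite{Bo}. What is needed from these sources is proved below.

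\begin{theorem}\label{main}
The problem \eqref{BE}--\eqref{BC} has a solution for every $\e>0$ and $U\ge1$. The critical Knudsen number satisfies $1/64\le\e_c\le128$. For each $\e\ne\e_c$ there are positive constants $U_0,c,C,\alpha$ such that the following holds for $U\ge U_0$.
\begin{enumerate}
\item[1)] If $\e<\e_c$, every solution is \emph{ignited}:
\begin{equation}\label{ign}
cU^2\le\Sigma\le CU^2,\qquad cU^2\le \Pi\le CU^2.
\end{equation}
\item[2)] If $\e>\e_c$, there is a \emph{quenched} solution:
\begin{equation}\label{que}
cU\le\Sigma\le CU,\qquad cU\le\Pi\le CU,
\end{equation}
\begin{equation}\label{blocks}
\int_{-1}^1\!\int_{|v-\operatorname{sgn}(y)Ue|>R}F\,dv\,dy\le C\big(R^{-2}+U^{-\alpha}\big)\qquad\text{for all }R>0.
\end{equation}
Every solution is either quenched or ignited.
\item[3)] If $\e$ exceeds an absolute constant $\e_1$, every solution is quenched.
\end{enumerate}
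\end{theorem}

\begin{remark}
By \eqref{blocks}, a quenched gas consists of two blocks sliding on each other along the plane $y=0$, although its mean free path is comparable to the distance between the plates. The molecules with $|v_y|\le U^{1/4}$ contribute at most $U^{1/2}$ to the mean pressure. So the pressure is due to a population whose mass vanishes in the limit. In this sense the quenched state displays a ghost effect at finite Knudsen number.
\end{remark}

\begin{remark}
We do not treat $\e=\e_c$, curved walls, or solutions without the symmetry \eqref{sym}. We do not exclude that ignited solutions coexist with the quenched ones for $\e_c<\e\le\e_1$. The numerical bounds on $\e_c$ are crude.
\end{remark}

\section{A priori estimates}

\subsection{Scaling and notation}

Set $\xi=v_y$, $\vt=1/U\le1$, $\ell=1/\e$ and $f(y,v)=\e^{-1}U^3F(y,Uv)$. We write $\|h\|=\iint|h|\,dv\,dy$. The problem becomes
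\begin{equation}\label{P}
\xi\partial_yf=Q(f,f),\qquad \|f\|=2\ell,\qquad f(\pm1,v)=JM_\pm(v)\quad\text{for }\pm\xi<0,
\end{equation}
with $M_\pm=(2\pi\vt^4)^{-1}\exp(-|v\mp e|^2/2\vt^2)$ and an unknown $J>0$. Conversely, the mass flux $\int\xi f\,dv$ of a symmetric solution of \eqref{P} is constant and odd in $y$. It therefore vanishes, and \eqref{BC} holds. From now on a solution is a symmetric solution of \eqref{P}, for some $J>0$ and $\ell>0$. Put
\[
\tau=-\int\xi v_xf\,dv,\qquad p=\int\xi^2f\,dv,\qquad E=\int_{\xi>0}\xi|v-e|^2f(1,v)\,dv,
\]
so that $\Sigma=\e U^2\tau$ and $\Pi=\e U^2p$. We also use $\jv=(1+|v|^2)^{1/2}$, $\rho_k=\int\jv^kf\,dv$, $\rho=\rho_0$, $\nu=\nu[f]$, $g=v-v_*$, $f_*=f(y,v_*)$ and
\[
\pr{\Lambda}=\iiint\Lambda(v,v_*)\,ff_*\,dv\,dv_*\,dy .
\]

Let $\E$ be the average over $\omega\in S^2$. Then $v'$ is uniformly distributed on the sphere with diameter $[v,v_*]$. With $\Delta\phi=2\E\phi(v')-\phi(v)-\phi(v_*)$,
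\[
\int Q^+(f,h)\phi\,dv=\iint|g|\,\E\phi(v')\,fh_*,\qquad \int Q(f,f)\phi\,dv=\frac12\iint|g|\,\Delta\phi\,ff_* .
\]
Since $\Delta$ annihilates affine functions, $|\Delta\phi|\le C|g|^2\sup|D^2\phi|$.

By Archimedes' theorem, \emph{the component of $v'$ in any direction is uniformly distributed on an interval of length $|g|$}, centered at that component of $(v+v_*)/2$. We use this constantly. In particular, for $0<a<1$ and $\eta>0$,
\begin{equation}\label{graz}
\E|\xi'|^{-a}\le C_a(|g|+|\xi|)^{-a},\qquad
|g|\,\E|\xi'|^{-a}\le\eta\,|g||\xi|^{-a}+C_{a,\eta}|\xi|^{1-a}.
\end{equation}
The second bound follows from the first by distinguishing whether $|g|/|\xi|$ is large or not.

If $h\ge0$ solves $\xi\partial_yh+\nu h=b\ge0$ with incoming data $h_{\rm in}$, integration in $y$ gives, for any weight $W(v)\ge0$,
\begin{equation}\label{tr}
\max\Big\{\|\nu Wh\|,\ \sup_y\int|\xi|Wh\,dv\Big\}\le\|Wb\|+\int|\xi|Wh_{\rm in}\,dv .
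\end{equation}

\subsection{Moments}

\begin{lemma}\label{mom}
Every solution with $\ell\le\ell_1$ satisfies, with $C$ depending only on $\ell_1$,
\begin{gather}
\vt J\le p,\qquad p+E\le CJ,\qquad E=2\tau+4\vt^2J,\label{m1}\\
\pr{|g|^2}\le Cp,\qquad |\tau|+E\le C\ell^{-1/2}p,\label{m2}\\
\sup_y\int|\xi|^3f\,dv+\pr{|g|^3}\le CE,\qquad p^3\le C\ell E^2,\qquad p\le C,\label{m3}\\
\|\jv^3f\|\le C(1+E/p)^3.\label{m4}
\end{gather}
\end{lemma}

\begin{proof}
The molecules emitted by a wall carry the mass flux $J$ and the pressure $\sqrt{\pi/2}\,\vt J$. Their flux of $|v\mp e|^2$ is $4\vt^2J$. The flux $\int\xi|v|^2f\,dv$ is constant and odd, hence zero, so $\int\xi|v-e|^2f\,dv=2\tau$. At $y=1$ this is the identity in \eqref{m1}. The inequalities in \eqref{m1} follow from it and from
\[
\tau=\int_{\xi>0}\xi(1-v_x)f(1,v)\,dv\le(JE)^{1/2},\qquad p\le(JE)^{1/2}+2\vt J .
\]

Test the equation with $|\xi|$. Since $\E|\xi'|\ge|g|/4$,
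\[
\tfrac12\pr{|g|^2}\le4p+2\pr{|g||\xi|}\le4p+\tfrac14\pr{|g|^2}+8\ell p .
\]
The mass flux vanishes, so $\pr{g_xg_y}=-4\ell\tau$ and $\pr{g_y^2}=4\ell p$. The Schwarz inequality and \eqref{m1} give \eqref{m2}.

Let $Z(y)=\int\xi_+^3f\,dv$. If $|g|\ge8(|\xi|+|\xi_*|)$, then $2\E(\xi'_+)^2\ge\frac23(\frac7{16})^3|g|^2\ge\xi^2+\xi_*^2$, so that $\Delta(\xi_+^2)\ge0$. Hence
\[
Z'\ge-8\iint(|\xi|+|\xi_*|)\xi_+^2ff_*=-8\rho Z-16\int\xi_+f\,dv\int\xi_+^2f\,dv\ge-24\rho Z,
\]
by the vanishing of the mass flux and H\"older's inequality. Thus $Z(y)\le\exp(48\ell)Z(1)\le CE$. By symmetry $\int|\xi|^3f\,dv\le CE$. Now test with $\xi^2$, using $\Delta\xi^2=|g|^2/6-g_y^2/2$:
\[
\pr{|g|^3}\le CE+3\pr{|g|g_y^2}\le CE+\tfrac12\pr{|g|^3}+C\pr{|\xi|^3}.
\]
This gives the first bound in \eqref{m3}. H\"older's inequality gives $p^3\le C\rho E^2$. Integrating in $y$ and using \eqref{m2}, we get $p^3\le C\ell E^2\le Cp^2$.

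Finally let $\bar v(y)=p^{-1}\int\xi^2vf\,dv$. Testing with $\xi v$ bounds its oscillation by $C\pr{|g|^3}/p$, while $|\bar v(1)-e|\le(E+4\vt^2J)/p$. So $|\bar v|\le C(1+E/p)$. For every $v_*$,
\[
p\,|v_*-\bar v|\le\int\xi^2|g|f\,dv\le(CE)^{2/3}\Big(\int|g|^3f\,dv\Big)^{1/3}.
\]
Cubing and integrating against $f_*$ gives \eqref{m4}.
\end{proof}

If either $\ell$ or $\vt$ is bounded below, then $E/p$ is bounded, and therefore
\begin{equation}\label{depth}
\int_{-1}^1\nu(y,v)\,dy\le C\jv .
\end{equation}
So molecules with $|v|$ bounded and $|\xi|$ bounded below are attenuated at most by a fixed factor along their flight.

\section{Existence}

For $h\ge0$ put $\ell(h)=\frac12\|h\|$ and $p(h)=\frac12\|\xi^2h\|$. For a solution these are $\ell$ and $p$. In this section $\vt$ and $\ell_1$ are fixed, and constants may depend on them.

\begin{theorem}\label{exist}
Let $\Psi(h)=\psi(\ell(h),p(h))$, where $\psi$ is continuous on $[0,\infty)^2$, positively homogeneous of degree one, and $\psi(\ell,p)\ge\ell/\ell_1$. Then there is a solution with $\Psi(f)=1$.
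\end{theorem}

We need one estimate for the transport step. Let $\xi\partial_yh_1+\tilde\nu h_1=Q^+(h,h)$, with $\tilde\nu\ge\nu_0>0$ and zero incoming data. Use $|\xi|^{-1}\exp(-\nu_0t/|\xi|)\le(\nu_0t)^{-1/6}|\xi|^{-5/6}$ and \eqref{graz}. For $k\ge0$ and $0\le a\le1/12$ this gives
\begin{equation}\label{ker}
\int\frac{\jv^k}{|\xi|^{a}}h_1(y)\,dv\le\frac{C_k}{\nu_0^{1/6}}\int_{-1}^1\frac{dy'}{|y-y'|^{1/6}}\iint|g|^{1/6-a}\big(\jv^k+\langle v_*\rangle^k\big)h(y',v)h(y',v_*).
\end{equation}
This also holds for measures. Let $D_0=\{|v|\le3,\ \xi\ge1\}$.

\begin{lemma}\label{reg}
Let $f(y,\cdot)$ be a symmetric, weakly continuous family of non-negative measures, with all moments bounded and no mass on $\{\xi=0\}$. Suppose it satisfies \eqref{P}, integrated along characteristics, with $J>0$. Then $f$ is a solution, and
\begin{equation}\label{ent}
\iiint|g|\,\E\Big[(ff_*-f'f_*')\log\frac{ff_*}{f'f_*'}\Big]dv\,dv_*\,dy\le CJ\qquad\text{if }\ell\le\ell_1 .
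\end{equation}
\end{lemma}

\begin{proof}
Until the last sentence, constants may depend on $f$. The incoming data give $f\ge c$ on $D_0$, so $\nu\ge c$. By \eqref{ker}, $\int_{|\xi|<\eta}\jv^kf\le C_k\eta^{1/12}$.

The uniform probability on the sphere with diameter $[v_1,v_2]$ is
\begin{equation}\label{sph}
\pi^{-1}|v_1-v_2|^{-1}\,\delta\big((v-v_1)\cdot(v-v_2)\big)\,dv .
\end{equation}
Hence $Q^+(h,f)(v)\le L\int|v-v_*|^{-1}f(dv_*)$ whenever all one-dimensional marginals of $h$ have densities bounded by $L$. By Archimedes' theorem, the marginals of $Q^+(f,f)$ are bounded by $\rho^2$. So those of $f\one_{|\xi|\ge\eta}$ are bounded by $C/\eta$. Splitting one argument of $Q^+=Q^+(f,f)$ at $|\xi|=\eta$, we obtain for $D\subset[-1,1]\times\R^3$
\[
\int_DQ^+\le C\eta^{-1}|D|^{2/3}+C\eta^{1/12}.
\]
Optimizing in $\eta$ shows that $Q^+$ is a function in $L^1\cap L^r$ for some $r>1$. So $f$ is a function. It is Lipschitz in $y$ with values in each weighted $L^1$-space on $\{|\xi|\ge\eta\}$, and hence it is a solution.

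Multiplying the equation by $f^{r-1}$, for each $v$, gives $\|\nu f^r\|<\infty$. Thus $\nu f|\log f|$ and $Q^+\log_+f$ are integrable. The outgoing flux of $f\log f$ is bounded below in terms of the moments. The identity $\xi\partial_y(f\log f-f)=Q(f,f)\log f$ then shows that $Q^+\log_-f$ is integrable too. This justifies the $H$-theorem: the left side of \eqref{ent} is four times the incoming flux of $f\log(f/J)$ minus four times the outgoing one. The former flux is at most $CJ$ and the latter at least $-C(J+E)\ge-CJ$.
\end{proof}

\begin{lemma}\label{apr}
Every solution with $\ell\le\ell_1$ satisfies $J\le C$ and $\sup_y\rho_2\le CJ$.
\end{lemma}

\begin{proof}
The bound on $J$ is in Lemma \ref{mom}. By \eqref{depth}, $f\ge cJ$ on $D_0$, so $\nu\ge cJ$.

\step1 We show that $m(\eta)=\|f\one_{|\xi|\le\eta}\|$ tends to $0$ with $\eta$, uniformly in $f$. For $K\ge2$,
\[
ff_*\le Kf'f_*'+\frac2{\log K}(ff_*-f'f_*')\log\frac{ff_*}{f'f'_*}.
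\]
Multiply by $|g|$ and integrate over $|\xi|\le\eta\le1/2$, $v_*\in D_0$ and $|\xi'|,|\xi_*'|\ge1/16$. Here $|g|\ge1/2$, so the last condition has probability at least $1/2$. In the term with $f'f'_*$, exchange pre- and post-collisional variables. With \eqref{ent} we get
\[
cJ\,m(\eta)\le CK\eta\,p^2+\frac{CJ}{\log K}.
\]
Since $p^2\le CJ$, the claim follows.

\step2 Let $Z=\||\xi|^{-3/4}Q^+(f,f)\|$, which is finite by \eqref{graz}. The pairs with $|g|+|\xi|\ge\eta$ contribute at most $C_\eta\pr{|g|(|g|+|\xi|)}\le C_\eta J$. The other pairs have $|\xi_*|\le\eta$. By \eqref{graz} and \eqref{tr} they contribute at most $(\eta'+C_{\eta'}m(\eta))(Z+CJ)$. Choosing $\eta'$ and then $\eta$ small gives $Z\le CJ$. By \eqref{tr} again,
\[
\pr{|g|^{1/4}}\le\pr{|g||\xi|^{-3/4}+|\xi|^{1/4}}\le CJ .
\]

\step3 Let $\bar\rho=\sup\rho$. By H\"older's inequality, $\iint|g|^{1/6}ff_*$ has norm at most $C\bar\rho^{2/3}J^{2/3}$ in $L^{3/2}(dy)$. So \eqref{ker} gives $\bar\rho\le CJ+CJ^{1/2}\bar\rho^{2/3}$, that is $\bar\rho\le CJ$. Next, $\rho_{13/6}\le\rho^{5/18}\rho_3^{13/18}$, so by \eqref{m4} its norm in $L^{18/13}(dy)$ is at most $CJ^{5/18}$. Then \eqref{ker} with $k=2$ gives $\rho_2\le CJ+CJ^{-1/6}J\,J^{5/18}\le CJ$.
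\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
We look for $f=\lambda h$ with $\lambda=J$. Let $\mathfrak m(h)=\sup_y\int\jv^2h$ and $h^0=M_-\one_{\xi>0}+M_+\one_{\xi<0}$. Choose $\lambda_1$ larger than the bound for $J$ in Lemma \ref{apr}. Choose $m_1$ larger than $\mathfrak m(h^0)$ and than the bound for $\mathfrak m(f/J)$. Let $\zeta:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,m_1]$ and to $0$ beyond $m_1+1$.

Let $\mathcal C$ be the convex cone of symmetric, weakly continuous families $h(y,\cdot)$ of finite non-negative measures. We give it the supremum over $y$ of the bounded Lipschitz norm. For $R\ge3$, let $h_R$ be $h$ multiplied by a continuous radial cutoff equal to $1$ for $|v|\le R$ and to $0$ for $|v|\ge2R$. Put
\[
\lambda=\lambda(h)=\zeta(\mathfrak m(h_R))\min\{\lambda_1,1/\Psi(h_R)\}.
\]
Let $\mathcal Th$ be the solution $h_1$ of
\[
\xi\partial_yh_1+\lambda\max\{\nu[h_R],\kappa\}h_1=\lambda Q^+(h_R,h_R)
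\]
with incoming data $M_\pm$, where $\kappa\in(0,1]$ is fixed below.

By \eqref{ker}, the part of $\mathcal Th$ due to the source has mass $O(\lambda^{5/6})$, and the mass of $\mathcal Th$ in $\{|\xi|<\eta\}$ is $O(\eta^{1/12})$, uniformly in $h$ and $y$. On $\{|\xi|\ge\eta\}$ the solution formula has a continuous kernel, and $\mathcal Th$ is uniformly Lipschitz in $y$. The source has compact support in $v$. Hence $\mathcal T$ maps $\mathcal C$ continuously into a compact subset of $\mathcal C$. By Schauder's theorem it has a fixed point $h$.

If $\lambda(h)=0$, then $h=h^0$, whereas $\lambda(h^0)>0$. So $\lambda>0$ and $\mathfrak m(h_R)\le m_1+1$. The attenuated incoming data then give $\nu[h_R]\ge\kappa_0\jv$, with $\kappa_0>0$ independent of $\kappa$ and $R$. We take $\kappa=\min(\kappa_0,1)$, so that the maximum equals $\nu[h_R]$.

The variable $|v'|^2$ is uniform on a subinterval of $[0,|v|^2+|v_*|^2]$ with the same center. By convexity, $\E|v'|^k\le\frac2{k+2}(|v|^2+|v_*|^2)^{k/2}$. For $k\ge3$, \eqref{tr} therefore gives
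\[
\lambda\big\||v|^k\nu[h_R]h\big\|\le C_k+\frac{4\lambda}{k+2}\big\||v|^k\nu[h_R]h\big\|+C_k\lambda\big\|\jv^{k-1}h_R\big\| .
\]
It follows that $\lambda\|\jv^kh_R\|\le C_k$ for all $k$. So each moment of $h_R$ has norm at most $C_k\lambda^{-1/2}$ in $L^2(dy)$. By \eqref{ker}, the part of $h$ due to the source has moments $O(\lambda^{1/3})$, even with the extra weight $|\xi|^{-1/12}$, uniformly in $y$ and $R$.

The compactness argument above now applies as $R\to\infty$. A limit $h$ satisfies $\xi\partial_yh=\lambda Q(h,h)$, with $\lambda=\zeta(\mathfrak m(h))\min\{\lambda_1,1/\Psi(h)\}$. As before $\lambda>0$, since otherwise $h=h^0$. By Lemma \ref{reg}, $f=\lambda h$ is a solution with $J=\lambda$. It has $\Psi(f)\le1$, hence $\ell\le\ell_1$. Lemma \ref{apr} gives $\lambda<\lambda_1$ and $\mathfrak m(h)\le m_1$. Therefore $\lambda=1/\Psi(h)$, that is $\Psi(f)=1$.
\end{proof}

\section{The cascade}

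\subsection{The critical thickness}

Let $X_\ell=[-\ell,\ell]\times\R^3$, and let $u(s)=e$ for $s\ge0$, $u(s)=-e$ for $s<0$. A state $x=(s,v)\in X_\ell$ describes a collision at $s$ with partner $v_*=u(s)$, so here $g=v-u(s)$. Define the collision and flight operators
\[
Ah(s,v)=2\,\E h(s,v'),\qquad
Th(s,v)=\int_{|s'|\le\ell,\ (s'-s)\xi>0}a(s')\exp\Big(-\Big|\int_s^{s'}a\Big|\Big)h(s',v)\,ds',
\]
where $a(s')=|v-u(s')|/|\xi|\ge1$. The kernel $\K=\K_\ell=AT$ leads from one generation of collisions to the next. It increases with $\ell$. Put
\[
\N_\ell=\sum_{n\ge0}\K_\ell^n1,\qquad \N^1_\ell=\sum_{n\ge0}\K_\ell^n\one_{|g|\ge1},\qquad
\ell_c=\sup\{\ell:\ \N_\ell(0,-e)<\infty\}.
\]
States with $g=0$ have no offspring and are never produced, and we discard them.

\begin{lemma}\label{acc}
1) For each $R$, the measures $\K^2(x,\cdot)$ with $1\le|g|\le R$ are supported in a fixed bounded set and are uniformly absolutely continuous with respect to Lebesgue measure.

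2) For every $x$, the measure $\sum_n\K^n(x,\cdot)$ charges every subset of $X_\ell$ of positive Lebesgue measure.
\end{lemma}

\begin{proof}
Let $v'$ result from the collision $x$, and let $v''$ result from a collision of $v'$ with $u'\in\{\pm e\}$. By \eqref{sph}, the density of $v''$ is
\[
\E\Big[\pi^{-1}|v'-u'|^{-1}\delta\big((v''-v')\cdot(v''-u')\big)\Big].
\]
The argument of $\delta$ is uniform on an interval of length $|g||v''-u'|$, and $|v'-u'|\ge|v''-u'|$ where it vanishes. So the density is at most $|g|^{-1}|v''-u'|^{-2}$. Given $v''$, the position of the next collision has density at most $(|v''|+1)/|\xi''|$. This proves 1).

Suppose $u'=u(s)=u$. Then the interval contains $0$ in its interior, and the density is positive, when
\begin{equation}\label{card}
0<|v''-u|<|g|\,\frac{1+\cos\theta}2,
\end{equation}
where $\theta$ is the angle between $v''-u$ and $g$. Flights can be arbitrarily short. So from a state interior to a layer, two generations lead with positive density to every velocity in the open set \eqref{card} and to every position downstream.

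The relative loss of speed in such a step can be made $O(\theta^2)$. Many small steps therefore turn $v-u$ through any angle, with arbitrarily small loss of speed and arbitrarily small displacement. By turning, flying and turning again, we reach with positive density almost all states of the same layer with smaller $|g|$. Turning $v-u$ almost to the direction of $u$ and then crossing $s=0$ increases $|g|$ by almost $2$. Repeating this, we reach almost all states.
\end{proof}

Let $V=\jv^4$.

\begin{theorem}\label{dich}
Let $\ell<\ell'$, and suppose that $\N^1_{\ell'}$ is finite at one state. Then $\K_\ell^nV\le Cq^nV$ on $X_\ell$ for some $q<1$.
\end{theorem}

\begin{proof}
\step1 We claim that $(1+\K_{\ell'}+\K_{\ell'}^2)\one_{|g|\ge1}\ge c$ on $X_\ell$. Take a state with $|g|<1$ and, say, $s\ge0$. Since $a\ge1$, a product $v'$ collides again in $[-\ell',\ell']$ with probability at least $1-\exp(\ell-\ell')$, whatever $v'$ is. If this happens in the left layer, then $|g|\ge1$ there.

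Otherwise consider the next product $v''$. By \eqref{card}, the event $\xi''\le-|v''-e|/2$ has positive probability. This probability depends only on the direction of the initial $g$, and continuously, so it is bounded below. Such a product reaches $s=0$ with probability at least $\exp(-2\ell')$. It then collides, with $|g|\ge1$, with probability at least $1-\exp(-\ell')$. This proves the claim.

It follows that $\N_\ell\le C\N^1_{\ell'}$. By Lemma \ref{acc}, 2), $\N_\ell$ is finite almost everywhere.

\step2 For a partner at rest, $|v'|^2$ is uniform on $[0,|v|^2]$. Hence
\begin{equation}\label{pov}
\K V\le AV\le\tfrac23V+C\jv^3 .
\end{equation}
Fix $R\ge3$ such that $\K V\le\frac34V$ when $|g|>R$. Let $n_j=\sum_{i<j}\K^i1$ and $m_j=\sup n_j/V$, which is finite. For $|g|>R$ we have $n_j\le1+\frac34m_jV$.

By Step 1 and Lemma \ref{acc}, 1), for each $\eta>0$ there is $L$ such that $\K^2(x,\{\N_\ell>L\})\le\eta$ whenever $1\le|g|\le R$. For these states,
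\begin{equation}\label{mid}
n_j\le3+\K^2n_j\le3+4L+C\eta\,m_j .
\end{equation}

To treat $|g|<1$, let $\K_0$ be the part of $\K$ in which the layer does not change. It commutes with dilations of $g$. So $m_j^0=\sup\sum_{i<j}\K_0^i1$ can be computed on the states with $|g|=1$. The argument for \eqref{mid}, with $\eta=1/2$, gives $m_j^0\le3+4L+m_j^0/2$. Thus $m_j^0\le m^0<\infty$. If $|g|<1$, all descendants which have not left the layer have $|g|<1$, and a first collision in the other layer has $1\le|g|\le3$. Therefore
\[
n_j\le m^0+2m^0\sup_{1\le|g|\le3}n_j\qquad\text{for }|g|<1 .
\]
Altogether $m_j\le\max\{C_\eta+C\eta m_j,\ 1+\frac34m_j\}$. For small $\eta$ this bounds $m_j$, so $\N_\ell\le CV$.

By \eqref{pov}, $\K V\le\frac34V+C$. So $G=\sum_n\K^nV$ satisfies $V\le G\le4V+C\N_\ell\le C_1V$. Then $\K G=G-V\le(1-1/C_1)G$, and the theorem follows.
\end{proof}

\begin{lemma}\label{bounds}
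$1/128\le\ell_c\le64$.
\end{lemma}

\begin{proof}
We have $\E|\xi'|^{-1/2}\le2\sqrt2\,|g|^{-1/2}$. A molecule collides in the layer with velocity $u$ with probability at most $(\ell|v-u|/|\xi|)^{1/2}$. Hence $TA|\xi|^{-1/2}\le(128\ell)^{1/2}|\xi|^{-1/2}$. After $n$ collisions starting from $(0,-e)$, the speed is at most $2n+1$. So $\K^n1(0,-e)\le C(2n+1)^{1/2}(128\ell)^{(n-1)/2}$, which is summable for $\ell<1/128$.

Now let $\ell=64$, and work in the right layer with $\mu=\xi/|g|$. A product has $\E\mu'=\frac23\mu$. It collides at $s+\mu't$, where $t$ is an independent exponential variable of mean $1$. Keep only the flights with $t\le2$, and let $\bar t$ be their mean length. Then $Z=s-32+2\bar t\mu$ has increments of mean zero and of size at most $6$.

The function $h=(30-|Z|)_+$ vanishes outside the layer. Its mean after one step is at least $h$ if $|Z|\ge6$, by convexity, and at least $h-6\ge\frac34h$ otherwise. So $\K h\ge\frac32(1-\exp(-2))h\ge h$, and $\N_{64}=\infty$ where $h>0$. By Theorem \ref{dich} this is incompatible with $\ell_c>64$.
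\end{proof}

\subsection{A Lyapunov function}

The next lemma puts subcriticality in a form that is stable under perturbations of the layers.

\begin{lemma}\label{lyap}
Let $\ell_1<\ell_c$. There are $\beta\in(0,1/4)$ and a function $H$ on $X_{\ell_1}$ such that, with $W=|\xi|^{-\beta}\jv^4$,
\begin{equation}\label{H1}
W\le H\le CW,\qquad TAH\le H-\tfrac12W.
\end{equation}
Moreover, if $v'$ results from a collision of $v$ with $v_*$, where $|v_*|\le2$ and $|v_*-u(s)|\le\eta|v-u(s)|$, $\eta\le1/2$, then
\begin{equation}\label{H2}
\big|2\E H(s,v')-AH(s,v)\big|\le C\eta^{1/2}W(v).
\end{equation}
\end{lemma}

\begin{proof}
Let $\LL=TA$. Since $\LL^n=T\K^{n-1}A$, Theorem \ref{dich} gives an $n$ with $\LL^nV\le V/4$. By \eqref{graz}, $\LL(|\xi|^{-1/2}V)\le C|\xi|^{-1/2}V$. H\"older's inequality gives $\LL^nW\le4^{2\beta-1}C^{2\beta n}W\le W/2$ for small $\beta$. So $H=\sum_{j<n}\LL^jW$ satisfies \eqref{H1}.

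Put $W_1=|\xi|^{-1/2}W$. Call $h\ge0$ regular if $h\le CW$ and
\[
|h(s,v)-h(s,\tilde v)|\le C|v-\tilde v|^{1/2}\big(W_1(v)+W_1(\tilde v)\big).
\]
For $|v-\tilde v|\ge|\xi|/8$ the second condition follows from the first. The function $W$ is regular. For fixed $\omega$, $v'$ is a $1$-Lipschitz function of $v$ and of $v_*$. By \eqref{graz}, $\E W_1(v')\le C(|g|+|\xi|)^{-1/2}W(v)$ when $|v_*|\le2$. Hence $A$ preserves regularity, and \eqref{H2} holds for every regular function.

If two collision rates satisfy $|\tilde a/a-1|\le t\le1/2$, then the densities of the first collision satisfy
\begin{equation}\label{TV}
\int\Big|\tilde a\exp\Big(-\Big|\int_s^{s'}\tilde a\Big|\Big)-a\exp\Big(-\Big|\int_s^{s'}a\Big|\Big)\Big|\,ds'\le Ct .
\end{equation}
With $t=3|v-\tilde v|/|\xi|$, this shows that $T$ preserves regularity. So $H$ is regular.
\end{proof}

\section{The ignited regime}

\begin{theorem}\label{cold}
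Let $f_n$ be solutions with $\vt_n\to0$, $p_n\to0$ and $\ell_n\to\ell\in(0,\infty)$. Then $\|f_n\one_{|v-u(y)|>t}\|\to0$ for every $t>0$, and $\ell\le\ell_c$.
\end{theorem}

\begin{proof}
We pass to subsequences freely and drop the index from $f$, $p$, $J$. Since $J\le p/\vt$, the flux emitted by a wall at a fixed distance from its velocity is $o(p)$, with any polynomial weight.

\step1 \emph{The limit objects.} Introduce the mass coordinate $s=\int_0^y\rho$. Let $\mu_n$ be the image of $f\,dy\,dv$ in the variables $(s,v)$. Let $\Gamma_n$ be the image of $p^{-1}|g|ff_*\,dy\,dv\,dv_*$ in the variables $(s,v,v_*)$.

By Lemma \ref{mom}, $\mu_n\to\mu$ weakly, together with first moments. The limit is carried by $\{\xi=0\}$, and its $s$-marginal is Lebesgue measure on $[-\ell,\ell]$. By \eqref{m2}, $\int|g|\,d\Gamma_n\le C$. So $\Gamma_n\to\Gamma$ vaguely on $\{g\ne0\}$, and $\int|g|\,d\Gamma\le C$. The measure $\Gamma$ is invariant under $v\leftrightarrow v_*$ and under the change of sign of all variables.

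For $\phi\in C_c^2(\R^3)$, the function $\Delta\phi/|g|$ is continuous and vanishes on the diagonal and at infinity. Hence $\int|\Delta\phi|\,d\Gamma_n\to\int|\Delta\phi|\,d\Gamma$. Likewise, if continuous functions $\zeta_n(s)$ converge uniformly to $\zeta$,
\begin{equation}\label{limQ}
\frac1p\iint\zeta_n\,\phi\,Q(f,f)\,dv\,dy\to\frac12\int\zeta\,\Delta\phi\,d\Gamma .
\end{equation}

On $\{|\xi|>\eta,\ |g|<R\}$, the $(s,v_*)$-marginal of $\Gamma_n$ is at most $R\eta^{-2}\mu_n$. Therefore
\begin{equation}\label{ac}
\text{the $(s,v_*)$-marginal of $\one_{\xi\ne0}\Gamma$ is absolutely continuous with respect to $\mu$.}
\end{equation}
In particular $\xi\xi_*=0$ almost everywhere for $\Gamma$.

Finally, integrate the equation along characteristics and discard the incoming data. For $h\ge0$ continuous with compact support in $\{\xi\ne0,\ g\ne0\}$, we get $\int h\,d\Gamma_n\ge\int\E[T_{\mu_n}h(s,v')]\,d\Gamma_n$, where
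\[
T_\mu h(s,v)=\int_{(s'-s)\xi>0}\frac{|v-w|}{|\xi|}\exp\Big(-\frac1{|\xi|}\int_{[s,s']\times\R^3}|v-\tilde w|\,\mu(d\tilde s,d\tilde w)\Big)h(s',v,w)\,\mu(ds',dw).
\]
The functions $T_{\mu_n}h$ are equicontinuous and converge uniformly to $T_\mu h$. By lower semicontinuity,
\begin{equation}\label{flight}
\int h\,d\Gamma\ge\int\E\big[T_\mu h(s,v')\big]\,d\Gamma .
\end{equation}
This is an inequality between measures, so it holds for all Borel $h\ge0$ supported in $\{\xi\ne0\}$.

\step2 \emph{$\Gamma\ne0$.} Suppose $\Gamma=0$. Then for $\phi\in C_c^2$ the flux $\int\xi\phi f\,dv$ is constant in $y$ up to $o(p)$. Let $0\le\chi_-\le1$ be smooth, equal to $1$ near $-e$ and supported in $|v+e|\le1/2$. Put $\chi_+(v)=\chi_-(-v)$ and $\chi_0=1-\chi_--\chi_+$.

The incoming fluxes of $\chi_0f$ are $o(p)$, and its net flux is constant up to $o(p)$. So its outgoing fluxes are $o(p)$ as well. Since $E\le Cp$, the Schwarz inequality gives $\int\xi^2\chi_0f(1,v)\,dv=o(p)$.

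The partial pressures $P_\pm=\int\xi^2\chi_\pm f\,dv$ are constant up to $o(p)$, and $P_-(1)=P_+(-1)$. Hence $P_-(1)=p/2+o(p)$. At $y=1$ the function $\chi_-f$ is outgoing up to $o(p)$, and $|\xi|\le1/2$ on its support. So $\int\xi\chi_-f\,dv\ge p-o(p)$ at $y=1$, and therefore at every $y$. For large $n$ it follows that $\int\chi_\pm f\,dv\ge p$ for all $y$.

Every $v_*$ is at distance at least $1/2$ from the support of $\chi_-$ or from that of $\chi_+$. So $\Gamma_n\{|v|\le2,\ |v_*|\le R,\ |g|\ge\frac12\}\ge\frac12\mu_n\{|v|\le R\}$, which is bounded below for large $R$. This contradicts $\Gamma=0$.

\step3 \emph{Every part of the gas is hit.} We claim that for Borel sets $D$,
\begin{equation}\label{hit}
\mu(D)>0\quad\Longrightarrow\quad\Gamma\{(s,v_*)\in D,\ \xi_*=0\}>0 .
\end{equation}
Call a collision oblique if $\xi\xi_*=0$ and $g$ is not parallel to the $y$-axis. Then $|g|>|\xi+\xi_*|$, so both signs of $\xi'$ have positive probability.

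The measure $\Gamma$ charges oblique collisions. This is clear if it charges $\{\xi=\xi_*=0\}$. Otherwise it charges $\{\xi\ne0\}$, and hence $\{|s|<\ell\}$ by \eqref{ac}. There is mass on both sides of such an $s$. For each $w$, almost no point $v'$ of a sphere has $v'-w$ parallel to the $y$-axis. So \eqref{flight} produces oblique collisions.

By symmetry, $\Gamma$ charges oblique collisions in $\{s\le0\}$ and in $\{s\ge0\}$. The former send molecules through all of $\{s>0\}$, and the latter through all of $\{s<0\}$. Now \eqref{flight} gives \eqref{hit}.

\step4 \emph{Identification of $\mu$.} Let $\chi=\chi(v_x,v_z)\ge0$ be smooth with compact support, and let $\psi_\eta(\xi)=(1-|\xi|/\eta)_+$. We make two choices:
\begin{itemize}
\item[(a)] $\chi$ vanishes near $\pm e$, and $\zeta_n=1$;
\item[(b)] $\chi=\chi_-(v_x,0,v_z)$, and $\zeta_n=\int_{-1}^y\!\int\chi_+f\,dv\,dy'$.
\end{itemize}
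The $\zeta_n$ are $1$-Lipschitz functions of $s$ and converge uniformly to some $\zeta$. Test the equation with $\zeta_n\chi\psi$, where $\psi$ is a mollification of $\psi_\eta$ supported in $|\xi|\le2\eta$. In both cases the incoming boundary terms are $o(p)$, and the outgoing ones are non-negative. In case (b), the term containing $\partial_y\zeta_n$ is at most $2\eta\pr{|g|^2}\le C\eta p$ in absolute value. By \eqref{limQ}, and then by dominated convergence as $\psi\to\psi_\eta$,
\begin{equation}\label{ero}
\int\zeta\,\Delta(\chi\psi_\eta)\,d\Gamma\ge-C\eta .
\end{equation}
The function $1-\psi_\eta$ is subadditive and $\xi'+\xi'_*=\xi+\xi_*$. Therefore
\begin{equation}\label{sub}
\Delta\psi_\eta\le0\qquad\text{when }\xi\xi_*=0 .
\end{equation}
It follows that $\Delta(\chi\psi_\eta)\le C|g|$ almost everywhere for $\Gamma$, uniformly in $\eta$. Also $\E\psi_\eta(\xi')\to0$ as $\eta\to0$. Fatou's lemma in \eqref{ero} yields $\int\zeta\chi(v_*)\one_{\xi_*=0}\,d\Gamma=0$. By \eqref{hit}, $\zeta\chi=0$ almost everywhere for $\mu$.

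Choice (a) shows that $\mu$ is carried by $v=\pm e$. In choice (b) we then have $\zeta(s)=\mu([-\ell,s]\times\{e\})$, so the mass with velocity $-e$ lies to the left of the mass with velocity $e$. By symmetry $\mu=ds\,\delta_{u(s)}$. Since $s$ and $y$ have the same sign, this is the first assertion of the theorem.

\step5 \emph{$\ell\le\ell_c$.} Let $\Gamma^1$ be the $(s,v)$-marginal of $\one_{\xi\ne0}\Gamma$. It is non-zero by \eqref{flight}, and $\Gamma^1\{|g|\ge1\}<\infty$. By \eqref{ac}, $v_*=u(s)$ on $\{\xi\ne0\}$. The sets $\{\xi\ne0\}$ and $\{\xi_*\ne0\}$ are essentially disjoint and contribute equally to the right side of \eqref{flight}. Hence $\Gamma^1\ge\Gamma^1\K_\ell$. By Lemma \ref{acc}, $\Gamma^1$ charges every set of positive Lebesgue measure.

Let $\ell'<\ell$. Let $\Gamma^0$ be the restriction to $X_{\ell'}$ of $(\one_{|s|>\ell'}\Gamma^1)\K_\ell$, which is non-zero. On $X_{\ell'}$ we have $\Gamma^1\ge\Gamma^0+\Gamma^1\K_{\ell'}$. Iterating,
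\[
\int\N^1_{\ell'}\,d\Gamma^0\le\Gamma^1\{|g|\ge1\}<\infty .
\]
By Theorem \ref{dich}, $\ell'\le\ell_c$. Since $\ell'<\ell$ was arbitrary, the proof is complete.
\end{proof}

\section{The quenched regime}

Fix $\ell_1<\ell_c$, and take $\beta$, $W$, $H$ from Lemma \ref{lyap}. Note that $W\ge\max(1,|\xi|)$. In this section $f$ is a solution with $\ell\le\ell_1$.

\subsection{Cold and hot molecules}

Let $\vt\le w\le1/8$ and $B_\pm=\{|v\mp e|\le1/4\}$. Define $f_-$ by
\[
\xi\partial_yf_-+\nu f_-=\one_{|v+e|\le w}Q^+(f,f)+\one_{w<|v+e|\le1/4}Q^+(f_-,f_-),
\]
with incoming data $\one_{B_-}f$ at both walls. Here $\nu=\nu[f]$. Monotone iteration from $0$ gives a solution with $0\le f_-\le\one_{B_-}f$, and $f_-=f$ for $|v+e|\le w$. Put
\[
f_+(y,v)=f_-(-y,-v),\qquad f_h=f-f_--f_+\ge0 .
\]
We call $f_\pm$ cold and $f_h$ hot. Let $x_\pm=\one_{\R^3\setminus B_\pm}Q^+(f_\pm,f_\pm)$ and
\begin{gather*}
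b=2Q^+(f_h,f_-+f_+)+Q^+(f_h,f_h)+2Q^+(f_-,f_+)+x_-+x_+,\\
r=\nu[f-f_-]f_-+x_-,\qquad S=\one_{|v+e|\le w}\,b .
\end{gather*}
With $O=\{\min_\pm|v\pm e|>w\}$, the function $f_h$ is supported in $O$, and
\begin{align}
\xi\partial_yf_h+\nu f_h&=\one_O\,b,\label{hot}\\
\xi\partial_yf_-&=Q(f_-,f_-)-r+S.\label{col}
\end{align}
The incoming data of $f_h$, and those of $f_-$ at $y=1$, are Maxwellian tails. Their fluxes are $O(\vt^5J)$, also with the weight $W$.

We measure the hot population by
\[
\B=\|Wb\|+\vt^4J,
\]
which is finite by \eqref{graz}. From \eqref{tr} and the definitions,
\begin{equation}\label{Bb}
\|\nu Wf_h\|+\sup_y\int|\xi|Wf_h\,dv\le C\B,\qquad\|r\|\le\B,\qquad\|S\|\le w^\beta\B .
\end{equation}
Let $\rho_\pm=\int f_\pm\,dv$. The rate of collisions between the two cold populations is comparable to
\[
N=\int_{-1}^1\rho_-\rho_+\,dy .
\]
We say that $f$ is \emph{concentrated at scale $w$} if
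\begin{equation}\label{conc}
\big\|f\one_{|v-u(y)|>\eta_0w}\big\|\le\eta_0 ,
\end{equation}
where $\eta_0\in(0,1/2)$ is the constant of the next lemma.

\begin{lemma}\label{lin}
There are $\eta_0$ and $C$, depending only on $\ell_1$, such that \eqref{conc} implies
\[
\B\le C\big(N+(p\|x_-\|)^{1/2}+\vt^4J\big).
\]
\end{lemma}

\begin{proof}
Let $f_0=f\one_{|v-u(y)|\le\eta_0w}\le f_-+f_+$, so that $\|f-f_0\|\le\eta_0$. Write $b=2Q^+(f_h,f_0)+b_1+b_2$, with
\[
b_1=2Q^+(f_h,f_-+f_+-f_0)+Q^+(f_h,f_h),\qquad b_2=2Q^+(f_-,f_+)+x_-+x_+ .
\]

\step1 Use the coordinate $s(y)=\int_0^y\!\int f_0$, which lies in $[-\ell_1,\ell_1]$, and regard $H$ as the function $H(s(y),v)$. Since $\nu\ge\nu[f_0]$, the function $f_h$ is bounded by the solution of \eqref{hot} with $\nu$ replaced by $\nu[f_0]$.

For $v\in O$, the partners in $f_0$ satisfy $|v_*-u|\le\eta_0|v-u|$. So the collision rate of $v$ with $f_0$, per unit of $s$, is within a factor $1\pm\eta_0$ of the rate $a$ of Section 4. By \eqref{TV}, \eqref{H2} and \eqref{H1}, a molecule born at $(y,v)$ with $v\in O$ contributes to $\|2HQ^+(f_h,f_0)\|$ at most
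\[
TAH+C\eta_0^{1/2}W\le H-\tfrac14W,
\]
if $\eta_0$ is small. Since $H-W/4\ge0$ everywhere,
\[
\|Hb\|\le\|(H-\tfrac14W)b\|+C\vt^4J+C\|W(b_1+b_2)\| .
\]
Hence $\B\le C(\|Wb_1\|+\|Wb_2\|+\vt^4J)$.

\step2 In $b_1$ the partner of the hot molecule belongs to $f-f_0$. Either $|v_*|\le2$, or by symmetry we may assume $|v_*|\le|v|$. In both cases $\langle v'\rangle\le C\jv$. By \eqref{graz} and \eqref{Bb},
\[
\|Wb_1\|\le C\eta\|\nu Wf_h\|+C_\eta\|f-f_0\|\sup_y\int|\xi|Wf_h\,dv\le(C\eta+C_\eta\eta_0)\B .
\]
This is absorbed by choosing $\eta$ and then $\eta_0$ small.

\step3 In $Q^+(f_-,f_+)$ we have $3/2\le|g|\le5/2$, so $\|WQ^+(f_-,f_+)\|\le CN$. To bound $x_-$, let $\chi=(|v+e|-1/8)_+$ and
\[
Y=\big\|\chi^2|\xi|^{-2\beta}Q^+(f_-,f_-)\big\|<\infty .
\]
We have $\chi(v')^2\le2\chi(v)^2\one_{\chi(v_*)>0}+2|g|^2$, and $\|f_-\one_{\chi>0}\|\le\eta_0$. Where $\chi>0$, the source of $f_-$ is at most $Q^+(f_-,f_-)$, and its incoming data are tails. So \eqref{graz} and \eqref{tr} give
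\[
Y\le(C\eta+C_\eta\eta_0)(Y+Cp)+C\pr{|g|^2},
\]
that is $Y\le Cp$. By the Schwarz inequality, $\|Wx_\pm\|\le C(Y\|x_-\|)^{1/2}\le C(p\|x_-\|)^{1/2}$.
\end{proof}

\subsection{Descent in the velocity scale}

From now on also $\ell\ge\ell_0>0$, and constants may depend on $\ell_0$. Put
\[
\gamma=\vt+w^{1+\beta/2},\qquad P(y)=\int\xi^2f_-\,dv .
\]

\begin{lemma}\label{desc}
If $w$ is small enough and \eqref{conc} holds, then
\begin{gather}
\sup P+\||\xi|r\|+\vt J\le C\gamma\B,\qquad r\ge c\B f_-,\label{d1}\\
c\B\le\tau\le Cp,\qquad p\le C\B,\qquad \B\le C\gamma,\label{d2}\\
\big\|f\one_{|v-u(y)|>t}\big\|\le C\big(\gamma^2t^{-2}+w^{\beta/3}\big)\qquad\text{for all }t>0.\label{d3}
\end{gather}
\end{lemma}

\begin{proof}
\step1 \emph{Balances for the cold gas.} Let $\Phi(y)=\int\xi f_-\,dv$, and let $\Phi_1$ be the outgoing flux of $f_-$ at $y=1$. Let $I=\vt^2J+w^{2+\beta}\B$. The mass and energy balances for \eqref{col}, with \eqref{Bb}, give
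\begin{gather}
\Phi_1+\int_y^1\!\int r\,dv\,dy'\le\Phi(y)+Cw^\beta\B,\label{mass}\\
\int_{\xi>0}\xi|v+e|^2f_-(1,v)\,dv+\big\||v+e|^2r\big\|\le CI.\label{ener}
\end{gather}
In particular $\||\xi|r\|\le C(\B I)^{1/2}$ and $\|x_-\|\le CI$.

Let $\tilde\rho=\int_{|v+e|\ge1/2}f\,dv$. By symmetry $\int\tilde\rho\,dy\ge\ell$, and clearly $r\ge\tilde\rho f_-/4$. Multiplying \eqref{mass} by $\tilde\rho$ and integrating, we get
\[
\Phi_1\le C\||\xi|r\|+Cw^\beta\B\le C\big(\B+(\B I)^{1/2}\big).
\]
The momentum balance and \eqref{ener} give
\[
\sup P\le P(1)+\||\xi|(r+S)\|\le C(\Phi_1I)^{1/2}+C(\B I)^{1/2}.
\]
Here the terms $\vt^5J$ and $w^{1+\beta}\B$ have been bounded by $(\B I)^{1/2}$. With $z=I/\B$ this reads $\sup P\le C\B(z^{1/2}+z^{3/4})$. Since $\vt J\le CP(-1)$,
\[
z\le C\vt(z^{1/2}+z^{3/4})+w^{2+\beta}.
\]
Hence $I\le C\gamma^2\B$, which gives the first bound in \eqref{d1}. Together with \eqref{Bb} it gives $p\le C\B$. Lemma \ref{lin} now reads $\B\le CN+C\gamma\B$. So for small $w$,
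\begin{equation}\label{BN}
\B\le CN .
\end{equation}

\step2 \emph{Erosion of the cold gas.} By symmetry, half of $N$ comes from $y\le0$. A collision between $f_-$ and $f_+$ has $|g|\ge3/2$ and $|\xi+\xi_*|\le1/2$. With probability at least $1/15$ it yields a product with $\xi'\ge1/3$. This product is hot, and $|v'|\le2$. By \eqref{depth} and \eqref{BN},
\[
\int_{\xi\ge1/3,\ |v|\le2}f_h(y,v)\,dv\ge c\B\qquad\text{for }0\le y\le1,
\]
and symmetrically for $y\le0$. Therefore
\begin{equation}\label{low}
\nu[f_h](y,v)\ge c\B\qquad\text{for }|\xi|\le1/4 ,
\end{equation}
which completes \eqref{d1}. We also get $E\ge c\B$, so that $2\tau=E-4\vt^2J\ge c\B$ for small $w$. The bound $\tau\le Cp$ is in \eqref{m2}.

By \eqref{ener} and \eqref{d1},
\begin{equation}\label{temp}
\big\||v+e|^2f_-\big\|\le CI/\B\le C\gamma^2 .
\end{equation}
Next, $\int_0^1\!\int r\ge N/2$. Averaging \eqref{mass} over $-1<y<0$ gives
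\[
N\le2\||\xi|f_-\|+Cw^\beta\B\le C\gamma+Cw^\beta\B .
\]
With \eqref{BN} this gives $\B\le C\gamma$, and \eqref{d2} is proved.

\step3 \emph{The remaining mass.} Split $f_h$ at $|\xi|=\eta=w^{1/3}$. By \eqref{low}, \eqref{Bb} and $p\le Cw$,
\[
\|f_h\|\le C\eta^\beta\B^{-1}\|\nu Wf_h\|+2p\,\eta^{-2}\le Cw^{\beta/3}.
\]
Let $m=\int_0^1\rho_-\,dy=\int_{-1}^0\rho_+\,dy$ be the cold mass on the wrong side. Test \eqref{col} with $\zeta(y)=\int_{-1}^y\rho_+$. Since $r\ge\rho_+f_-$,
\[
c\B m^2\le\|\zeta r\|\le\int\rho_+\Phi\,dy+Cw^\beta\B\le\||\xi|r\|+Cw^\beta\B\le Cw^\beta\B .
\]
So $m\le Cw^{\beta/2}$. These two bounds, \eqref{temp} and the symmetry give \eqref{d3}.
\end{proof}

\begin{theorem}\label{gap}
Let $0<\ell_0\le\ell_1<\ell_c$. There are positive constants $p_0,\vt_0,c,C$ with the following property. If a solution has $\ell\in[\ell_0,\ell_1]$, $\vt\le\vt_0$, and either $p\le p_0$ or $2\ell\le\eta_0$, then
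\[
c\vt\le\tau\le C\vt,\qquad c\vt\le p\le C\vt,\qquad
\big\|f\one_{|v-u(y)|>R\vt}\big\|\le C\big(R^{-2}+\vt^{\beta/3}\big)\quad\text{for }R>0 .
\]
\end{theorem}

\begin{proof}
Take $t=\eta_0w/2$ in \eqref{d3}, and note that $\gamma/w=\vt/w+w^{\beta/2}$. We find a small $w_0$ and a large $K$ such that, for $K\vt\le w\le w_0$, concentration at scale $w$ implies concentration at scale $w/2$, and hence at all larger scales.

Concentration at scale $w_0$ is trivial if $2\ell\le\eta_0$. If $p\le p_0$ it follows from Theorem \ref{cold}, provided $p_0$ and $\vt_0$ are small. By induction, $f$ is concentrated at scale $w=K\vt$. At this scale $\gamma\le C\vt$, and Lemma \ref{desc} gives all the assertions once we know that $\B\ge c\vt$.

Suppose instead that $\B/\vt\to0$ along a sequence with $\vt\to0$ and $\ell\to\bar\ell$. By \eqref{d1},
\[
\sup P+\||\xi|r\|\le C\vt\B,\qquad J\le C\B .
\]
Testing \eqref{col} with $|\xi|$, as in the proof of \eqref{m2}, gives $\iiint|g|^2f_-f_{-*}\le C\vt\B$. Let $\Gamma_n$ be the image of $\B^{-1}|g|f_-f_{-*}\,dy\,dv\,dv_*$ under the map to $(\xi,\xi_*,|g|)/\vt$. In the rescaled variables $\int|g|\,d\Gamma_n\le C$, and
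\[
\Gamma_n\{|\xi|>\eta,\ |\xi_*|>\eta,\ |g|<R\}\le CR\eta^{-4}\B/\vt\to0 .
\]
So a vague limit $\Gamma$ on $\{|g|>0\}$ is carried by $\{\xi\xi_*=0\}$.

Test \eqref{col} with $\psi(\xi/\vt)$, where $\psi$ is a mollification of $\psi_\eta$ supported in $[-2\eta,2\eta]$. By \eqref{d1},
\[
c\B\,\|\psi(\xi/\vt)f_-\|\le C\eta^2J+Cw^\beta\B+\frac\B2\int\Delta\psi\,d\Gamma_n .
\]
We have $\|f_-\|\to\bar\ell$, because $\|f_h\|\to0$. Also $\|(\xi/\vt)^2f_-\|\le C\B/\vt\to0$. Divide by $\B$ and pass to the limit as in \eqref{limQ}. Then let $\psi\to\psi_\eta$ and use \eqref{sub}. This gives $c\bar\ell\le C\eta^2$ for every $\eta>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\ell=1/\e$, and recall that $\Sigma=\e U^2\tau$ and $\Pi=\e U^2p$. Existence follows from Theorem \ref{exist} with $\Psi(h)=\ell(h)/\ell$. The bounds on $\e_c$ are Lemma \ref{bounds}.

Lemma \ref{mom} gives $p+\tau\le C$ and $2\tau\ge cp^{3/2}-4\vt p$. So for small $\vt$, any fixed lower bound on $p$ implies \eqref{ign}. If $\ell>\ell_c$, Theorem \ref{cold} provides such a lower bound for all solutions with $\vt$ small. This proves 1).

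Let $\ell<\ell_c$. Apply Theorem \ref{gap} with $\ell_1=\ell$ and $\ell_0=\min(\ell,\eta_0/2)$, and take $\vt$ so small that $C\vt<p_0$. A solution with $p\le p_0$ is quenched, with $\alpha=\beta/3$. A solution with $p>p_0$ is ignited. By Theorem \ref{exist} there is a solution $f$ with
\[
\max\Big\{\frac{\ell(f)}{\ell},\ \min\Big(\frac{\ell(f)}{\ell_0},\frac{p(f)}{p_0}\Big)\Big\}=1 .
\]
It has $\ell_0\le\ell(f)\le\ell$, and either $\ell(f)=\ell_0$ or $p(f)\le p_0$. So Theorem \ref{gap} applies to it and gives $p(f)<p_0$. The minimum is then less than $1$, which forces $\ell(f)=\ell$. Thus $f$ is a quenched solution of the prescribed mass, and 2) is proved.

Finally, fix $\ell_1=1/256$ and the corresponding $\eta_0$. If $\ell\le\min(\ell_1,\eta_0/2)$, then Theorem \ref{gap} with $\ell_0=\ell$ applies to every solution. This proves 3).
\end{proof}

\end{document}
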